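\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\Sph}{{\mathbb S}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\fm}{{\mathfrak m}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cF}{{\mathcal F}}

\theoremstyle{definition}
\newtheorem*{theorem*}{Theorem}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem*{remark*}{Remark}
\newtheorem{example}{Example}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\begin{document}

\title{Sublevels on the three-sphere and the four-sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider $n$ hemispheres in general position in the $d$-sphere. The level of a vertex of their arrangement is the number of closed hemispheres that miss it. Eckhoff, Linhart and Welzl conjectured that, for $k\le (n-d-2)/2$, the cyclic arrangement has the largest possible number of vertices of level at most $k$. We prove this for $d=3$ and $d=4$, for all $n$ and $k$ and with no further hypothesis on the arrangement. The proof attaches to a sublevel a vector space in characteristic two whose dimension is half its number of vertices, and bounds this dimension from below by means of quadratic forms supported on the middle level.
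\end{abstract}

\maketitle

\section{Introduction}

The objects counted in this paper are known under several names (vertices of levels, $j$-facets, cocircuits), and conventions differ, so we begin by fixing ours. A \emph{configuration} in $\RR^{d+1}$ is a family $V$ of vectors $v_p$, $p\in[n]=\{1,\dots,n\}$, any $d+1$ of which are linearly independent. For $u$ in the unit sphere $\Sph^d$, let
$$N(u),\qquad Z(u),\qquad P(u)$$
be the sets of those $p$ for which $\langle v_p,u\rangle$ is negative, zero and positive. The \emph{faces} of $V$ are the maximal subsets of $\Sph^d$ on which these three sets are constant. Faces of dimension $0$, $1$ and $d$ are \emph{vertices}, \emph{edges} and \emph{cells}. The \emph{level} of a face $F$ is $|N(F)|$, and $e_j=e_j(V)$ is the number of vertices of level $j$. We call $V$ \emph{pointed} if some cell has level $0$.

The \emph{cyclic} configuration consists of the vectors $(1,p,\dots,p^d)$. McMullen's Upper Bound Theorem \cite{Mc} says that it maximizes $e_0$. It does not maximize the individual numbers $e_j$, but Eckhoff \cite{Ec}, Linhart \cite{Li} and Welzl \cite{We} proposed, in slightly different forms, the following extension of McMullen's theorem.

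\begin{conjecture*}
For $0\le k\le (n-d-2)/2$, the cyclic configuration maximizes $e_0+\dots+e_k$ among all configurations of $n$ vectors in $\RR^{d+1}$.
\end{conjecture*}

For $d\le2$ this is due to Peck \cite{Pe} and to Alon and Gy\H{o}ri \cite{AG}. Linhart \cite{Li} proved the analogous bound for halfspaces in $\RR^d$, $d\le4$; this amounts to counting only the vertices in one open hemisphere. Welzl \cite{We} proved the conjecture for pointed configurations with $d=3$, using the Generalized Lower Bound Theorem for polytopes. In general, Clarkson and Shor \cite{CS} obtained the right order of magnitude for fixed $d$, and Wagner \cite{Wa} proved the bound up to a factor of $4$. More recently Streltsova and Wagner \cite{SW} settled the case $n=d+4$. We refer to \cite{SW} and \cite{HNS} for the history of the problem and its connection with crossing numbers.

Our main result settles the conjecture on $\Sph^3$ and $\Sph^4$.

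\begin{theorem*}
Let $V$ be any configuration of $n\ge d+2$ vectors in $\RR^{d+1}$, and let $0\le k\le(n-d-1)/2$. Then
$$
e_0+\dots+e_k\le
\begin{cases}
\displaystyle 2\sum_{j=0}^k (j+1)(n-j-2) & \text{if } d=3,\\[3mm]
\displaystyle \frac n2\sum_{j=0}^k (j+1)(n-j-3) & \text{if } d=4.
\end{cases}
$$
The cyclic configuration attains these bounds.
\end{theorem*}

\begin{remark*}
We do not prove the conjecture for $d\ge5$. It is also stated in \cite{SW} for faces of every dimension. The case of edges follows from the theorem, by \eqref{eq:edges} and its analogue for $d=4$, but we do not treat faces of dimension two or more.
\end{remark*}

\begin{example}\label{ex:cyclic}
{\bf The cyclic configuration.}
A vertex is a polynomial of degree $d$, up to a positive factor, with $d$ roots in $[n]$. The other $D=n-d$ points of $[n]$ are distributed among $d+1$ intervals, on which the sign of the polynomial alternates. For $d=3$ two intervals are negative and two are positive, so
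$$e_j=2(j+1)(D-j+1).$$
For $d=4$ the intervals split as $3+2$ or $2+3$, so
$$e_j=\binom{j+2}{2}(D-j+1)+(j+1)\binom{D-j+2}{2}=\frac n2(j+1)(D-j+1).$$
This proves the last assertion of the theorem.
\end{example}

\begin{example}
{\bf Linear dependences.}
Consider $n$ vectors in general position in $\RR^{n-4}$ or $\RR^{n-5}$. By Gale duality, their linear dependences of minimal support, taken up to a positive factor, are the vertices of a configuration with $d=3$ or $d=4$. The theorem therefore gives the sharp bound for the number of such dependences having at most $k$ negative coefficients. The corresponding bound in $\RR^{n-d-1}=\RR^3$ is the result of \cite{SW} mentioned above.
\end{example}

The paper is arranged as follows. In Section \ref{sec:main} we use the antipodal symmetry to restate the theorem as a \emph{lower} bound for the sublevels that reach the middle of the arrangement. We then reduce this bound to two statements about a vector space: one computes its dimension, and the other says that it maps onto a certain space of polynomials. The first is proved in Sections \ref{sec:res} and \ref{sec:dim}. The tool there is the cellular resolution of a monomial ideal, due to Bayer and Sturmfels \cite{BS} and applied to arrangements by Novik, Postnikov and Sturmfels \cite{NPS}.

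The second statement requires two quadratic forms, which we study in Sections \ref{sec:vert} and \ref{sec:edges}. The first is a sum over vertices. Testing polynomials against intersection points, with weights coming from Lagrange interpolation, is the method of OpenAI's proof of the Harary--Hill conjecture \cite{OA}; see also \cite{Ba}. Proving that a quadratic form is anisotropic by differentiating in characteristic two is an idea of Papadakis and Petrotou \cite{PP}. Its relation to van Kampen's obstruction, of which our first form is an instance, is explained by Adiprasito and Hakavuori \cite{AH}. No theorem from these papers is needed, nor is the $g$-theorem.

The first form only controls the levels up to the middle one. To get beyond it we use a second form, whose value is the homology class of a flow on the middle edges of the arrangement. Section \ref{sec:levels} combines the two, one level at a time. The elementary algebra that we need is collected in the Appendix.

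\section{The Main Result}\label{sec:main}

Unless stated otherwise, from now on $d=3$ and $D=n-3\ge2$. We fix integers $\ell$ and $m$ with
$$\frac{D-1}{2}\le \ell\le D-1,\qquad m=D-\ell .$$
In particular $\ell\ge1$ and $m\ge1$.

\begin{theorem}\label{th:lower}
Every configuration of $n$ vectors in $\RR^4$ satisfies
$$e_0+\dots+e_\ell\ \ge\ 2\sum_{j=0}^{\ell}(j+1)(D-j+1).$$
\end{theorem}

This implies the theorem of the introduction. Indeed, the antipodal map gives $e_j=e_{D-j}$, and there are $2\binom n3=2\sum_{j=0}^D(j+1)(D-j+1)$ vertices in all. Taking $\ell=D-1-k$ and passing to the complement gives the case $d=3$. If $d=4$, each great sphere $v_p^\perp\cap\Sph^4$ carries a configuration of $n-1$ vectors in $\RR^4$, with the same levels, and each vertex lies on four of these spheres. Hence
$$4(e_0+\dots+e_k)\le 2n\sum_{j=0}^k(j+1)(n-j-3).$$

We now describe the vector space that will prove Theorem \ref{th:lower}. Let
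$$K=\FF_2(t_1,\dots,t_n,c_1,\dots,c_n),\qquad R=K[\xi_0,\xi_1,\eta_0,\eta_1].$$
Thus all linear algebra will be in characteristic two. Let $R_{i,j}$ be the space of forms of degree $i$ in $\xi$ and degree $j$ in $\eta$, and let $I=(\eta_0,\eta_1)$. Put $\xi(t)=t\xi_0+\xi_1$ and $y(t)=t\eta_0+\eta_1$, and for $p\in[n]$ put
$$z_p=\xi(t_p),\qquad y_p=y(t_p),\qquad x_p=z_p+c_py_p .$$
For $A\subset[n]$ we write $x_A=\prod_{p\in A}x_p$, and similarly for the other letters. We also write
$$\Delta(A)=\prod_{a<b\text{ in }A}(t_a+t_b).$$
Any four of the $x_p$ are linearly independent: in the determinant of $x_1,\dots,x_4$, for instance, the coefficient of $c_1c_2$ is $(t_1+t_2)(t_3+t_4)$.

Let $H_p=\{u\in\Sph^3:\langle v_p,u\rangle\le0\}$. In $S=K[X_1,\dots,X_n]$ consider the monomial ideals
$$J=(X_{N(u)}:u\in\Sph^3),\qquad J_p=(X_{N(u)}:u\in H_p).$$
We make $R$ an $S$-algebra by $X_p\mapsto x_p$.

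\begin{definition}
Let $M=J\otimes_SR$, let $M^p\subset M$ be the image of $J_p\otimes_SR$, and let $\iota:M\to R$ be the natural map. Denote by $M_i$ the component of $M$ of degree $i$, and set
$$\cN(i,\delta)=\{f\in M_i[t]\ :\ \deg_t f\le\delta,\ \ f(t_p)\in M^p\text{ for all }p\}.$$
\end{definition}

Multiplication by $y(t)$ maps $\cN(\ell-1,m-1)$ into $\cN(\ell,m)$. The linear map
$$\pi:M_\ell[t]_{\le m}\to R_D,\qquad \pi(wt^\alpha)=\iota(w)\,\eta_0^{m-\alpha}\eta_1^\alpha,$$
vanishes on the image of this multiplication. Since $\dim R_{j,D-j}=(j+1)(D-j+1)$, Theorem \ref{th:lower} follows from the next two results.

\begin{theorem}\label{th:dim}
The quotient $\cN(\ell,m)/y(t)\,\cN(\ell-1,m-1)$ has dimension $\frac12(e_0+\dots+e_\ell)$.
\end{theorem}

\begin{theorem}\label{th:onto}
The space $\pi(\cN(\ell,m))$ contains $R_{j,D-j}$ for all $0\le j\le\ell$.
\end{theorem}

\section{Resolutions}\label{sec:res}

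For $A\subset[n]$ let $C_A=\{u\in\Sph^3:N(u)\subset A\}$. This is a closed union of faces. We have $X_A\in J$ exactly when $C_A\ne\emptyset$, and we then write $[A]$ for the class of $X_A$ in $M$. Note that
\begin{equation}\label{eq:support}
C_A\cap H_p\ne\emptyset\quad\Longrightarrow\quad [A]\in M^p .
\end{equation}

\begin{lemma}\label{lem:cones}
\begin{enumerate}
\item $C_A$ is empty or contractible, unless $A=[n]$.
\item $C_A\cap H_p$ is empty or contractible, unless $A=[n]-p$.
\item If $C_A\neq\emptyset$ and $|A|\le n-4$, then at least four indices $q\notin A$ belong to $Z(u)$ for some $u\in C_A$.
\end{enumerate}
\end{lemma}

\begin{proof}
The intersection of the sphere with a convex cone is empty or contractible, unless the cone is a nonzero linear subspace. Suppose that this happens in (1) or (2). Then all the functionals that define the cone vanish on it. So there are at most three of them, and they are independent. Prescribing their values, we find a point of the cone where one of them is nonzero, which is a contradiction. The only exceptions are the cases in which there is no inequality at all, or just the two opposite inequalities for $p$. These are the cases excluded in the statement.

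In (3) the cone contains no line. It therefore has an extreme ray, on which three functionals with indices outside $A$ vanish. Keep two of them equal to zero and move in the direction in which the third is positive. We leave $C_A$ before reaching the opposite ray, and at that point a fourth functional vanishes.
\end{proof}

\begin{proposition}\label{prop:res}
The modules $M$ and $M/M^p$ have graded free resolutions of length four over $R$. Their terms in position $i\le3$ are
$$\bigoplus_{\dim F=i}R(-|N(F)|)\qquad\text{and}\qquad\bigoplus_{\dim F=i,\ p\in P(F)}R(-|N(F)|),$$
and their last terms are $R(-n)$ and $R(-n+1)$. The projection $M\to M/M^p$ lifts to a map of resolutions that is multiplication by $x_p$ on the last terms. Moreover, $\ker\iota$ has finite length.
\end{proposition}

\begin{proof}
Let $\cF$ be the complex of free $S$-modules with one generator $[F]$, of multidegree $N(F)$, for every face $F$, and with
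$$\partial[F]=\sum_{F'}X_{N(F)-N(F')}[F'],$$
where $F'$ runs over the facets of $F$. Let $\cF^p$ be its quotient by the faces that lie in $H_p$. In a multidegree with support $A$, these are the cellular chain complexes of $C_A$ and of the pair $(C_A,C_A\cap H_p)$.

By Lemma \ref{lem:cones}, $H_0(\cF)=J$ and $H_0(\cF^p)=J/J_p$, and the only other homology is $H_3$. It occurs for $A=[n]$ in the first case and for $A\supset[n]-p$ in the second. In both cases it is free of rank one, generated respectively by
$$\sum_{F\text{ a cell}}X_{P(F)}[F]\qquad\text{and}\qquad\sum_{F\text{ a cell},\ p\in P(F)}X_{P(F)-p}[F].$$
The first generator maps to $X_p$ times the second. Adding one term in position four to each complex, we obtain free resolutions of $J$ and $J/J_p$ over $S$.

It remains to see that they stay exact after tensoring with $R$. A prime of $R$ other than $\fm=(\xi_0,\xi_1,\eta_0,\eta_1)$ contains at most three of the $x_q$. There is an antipodal pair of vertices $\pm u$ at which these indices belong to $Z$, and one of the two lies in $H_p$. So $J_p$ contains a monomial whose image is outside the prime, and $J_p=J=S$ after localization at the contracted prime. Hence $\ker\iota$ has finite length, and so does the homology of the tensored complexes in positive positions.

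The acyclicity lemma of Peskine and Szpiro \cite{PS} says that a complex of finitely generated free modules over a local ring, of length at most the depth of the ring, is acyclic if its homology in positive positions has finite length. It applies here because $R_\fm$ has depth four.
\end{proof}

\begin{lemma}\label{lem:torsion}
There is an injective $R$-linear map from $\ker\iota$ to the graded dual of $R$ that sends elements of degree $i$ to linear functionals on $R_{n-4-i}$. Moreover, $x_p$ annihilates $\ker\iota\cap M^p$.
\end{lemma}

\begin{proof}
We have $\ker\iota=H^0_\fm(M)$. Recall that $H^i_\fm(R)=0$ for $i\ne4$, and that $H^4_\fm(R)$ is the graded dual of $R(-4)$. Splitting the resolutions of Proposition \ref{prop:res} into short exact sequences gives injections
$$H^0_\fm(M)\to H^4_\fm(R(-n)),\qquad H^0_\fm(M/M^p)\to H^4_\fm(R(-n+1)).$$
The first one is the required map. Under these injections the projection to $M/M^p$ corresponds to multiplication by $x_p$, which gives the second assertion.
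\end{proof}

The next lemma will be used repeatedly.

\begin{lemma}\label{lem:indep}
Let $i\le n-4$ and $\delta\ge n-i-5$. For each $p$ let $\lambda_p$ be a linear functional on $M_i$ that vanishes on $M_i\cap M^p$. If $\sum_pt_p^\alpha\lambda_p=0$ for $0\le\alpha\le\delta$, then all the $\lambda_p$ are zero.
\end{lemma}

\begin{proof}
Call $A$ \emph{good} if $C_A$ is nonempty and meets $H_p$ for every $p\in A$. The sets $N(u)$ are good, and their classes generate $M$. Suppose that $A$ is good and $|A|\le n-4$, and take four indices $q$ as in Lemma \ref{lem:cones}(3). Then each $A\cup q$ is good, and the four forms $x_q$ span $R_1$. It follows by induction that $M_i$ is spanned by the classes of the good sets of size $i$.

For such a set $A$, \eqref{eq:support} shows that $\lambda_p([A])=0$ for all $p\in A$ and for four further indices. So at most $n-i-4\le\delta+1$ of the numbers $\lambda_p([A])$ are nonzero. Since Vandermonde matrices are invertible, all of them vanish.
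\end{proof}

\section{Counting dimensions}\label{sec:dim}

In this section we prove Theorem \ref{th:dim}.

\begin{lemma}\label{lem:inj}
Multiplication by $y(t)$ is injective on $\cN(\ell-1,m-1)$.
\end{lemma}

\begin{proof}
Suppose that $y(t)f=0$. Since $R[t]$ is a domain, the coefficients of $f$ lie in $\ker\iota$. By Lemma \ref{lem:torsion}, $f(t_p)$ is annihilated by $x_p$. It is also annihilated by $y_p$, and hence by $z_p$. Thus $\xi(t)f$, which has degree at most $m<n$ in $t$, vanishes at $n$ points, and so it is zero.

Now use Lemma \ref{lem:torsion} to regard $f$ as a linear map from $R_m$ to the polynomials in $t$ of degree less than $m$. The relations $\xi(t)f=y(t)f=0$ give
$$f(\xi_0^a\xi_1^b\eta_0^{a'}\eta_1^{b'})=t^{b+b'}f(\xi_0^{a+b}\eta_0^{a'+b'}).$$
For $a=a'=0$ the factor on the right is $t^m$, which forces $f(\xi_0^b\eta_0^{b'})=0$ whenever $b+b'=m$. The same formula then shows that $f=0$.
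\end{proof}

The space $\cN(i,\delta)$ is the kernel of the evaluation map
\begin{equation}\label{eq:eval}
M_i[t]_{\le\delta}\to\bigoplus_p(M/M^p)_i,\qquad f\mapsto(f(t_p))_p .
\end{equation}
By Lemma \ref{lem:indep} this map is surjective for $(i,\delta)=(\ell,m)$ and for $(i,\delta)=(\ell-1,m-1)$. For these two pairs Proposition \ref{prop:res} gives
$$\dim\cN(i,\delta)=\sum_{|N(F)|\le i}(-1)^{\dim F}\binom{i-|N(F)|+3}{3}\bigl(\delta+1-|P(F)|\bigr).$$
The last terms of the resolutions do not contribute, since $i\le n-4$.

If $F$ has dimension $h$ and level $\ell-r$, then $|P(F)|=m+h+r$. So $F$ contributes
$$(-1)^h\left[\binom{r+3}{3}-(h+r)\binom{r+2}{2}\right]$$
to $\dim\cN(\ell,m)-\dim\cN(\ell-1,m-1)$. Let $f_h(s)=\sum_{\dim F=h}s^{|N(F)|}$. The difference of the two dimensions is then the coefficient of $s^\ell$ in
\begin{equation}\label{eq:series}
\frac{(1-3s)f_0+2sf_1-(1+s)f_2+2f_3}{(1-s)^4}.
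\end{equation}

We simplify this with two of the known Dehn--Sommerville relations for levels (see \cite{SW2}), which we derive directly. A vertex of level $j$ lies on three edges of level $j$ and three of level $j+1$, so
\begin{equation}\label{eq:edges}
2f_1=3(1+s)f_0 .
\end{equation}
Every cell is a simple $3$-polytope, so twice its number of facets exceeds its number of vertices by four. We sum this over the cells, with weight $s^{\text{level}}$, and get
$$2(1+s)f_2-(1+s)^3f_0=4f_3 .$$
The numerator of \eqref{eq:series} is therefore
$$\Bigl(1+3s^2-\tfrac12(1+s)^3\Bigr)f_0=\tfrac12(1-s)^3f_0,$$
and \eqref{eq:series} equals $f_0/(2(1-s))$. Together with Lemma \ref{lem:inj}, this proves Theorem \ref{th:dim}.

\section{Sums over vertices}\label{sec:vert}

The results of this section and the next will be applied to $V$ and to its subconfigurations. We state them with $n$ denoting the number of vectors in the configuration at hand, and with $D=n-3$. In a sum over vertices, $N$, $Z$ and $P$ are the sets attached to the vertex. A sum over $\pm v$ has one term for each antipodal pair.

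Let $\cP_j$ be the space of binary forms of degree $j$, written in $\xi_0,\xi_1$, and let $\Pi(s)=\prod_p(s+t_p)$. We will often use the following observation: if a quadratic form $\Phi$ over $K$ has zero polarization, then it is additive, and
\begin{equation}\label{eq:additive}
\Phi\Bigl(\sum b_iE_i\Bigr)=\sum b_i^2\,\Phi(E_i).
\end{equation}

\begin{lemma}\label{lem:fill}
Let $n\ge4$. Let $\theta(N,P)\in K$ be defined for all disjoint sets $N,P$ with $|N|+|P|=D$ and $C_N\ne\emptyset$. Suppose that for all disjoint $N,P$ with $|N|+|P|=D-1$ and $C_N\neq\emptyset$, the function
$$a\mapsto\theta(N\cup a,P)+\theta(N,P\cup a)$$
on the four remaining indices is a polynomial of degree at most two in $t_a$. Then
$$\sum_v\Delta(Z)\,\theta(N,P)=0 .$$
\end{lemma}

\begin{proof}
To a partition $(N,Z,P)$ of $[n]$ associate the face of the cube $[0,1]^n$ on which the coordinates in $N$ are $1$ and those in $P$ are $0$. The faces with $C_N\ne\emptyset$ form a subcomplex. This subcomplex is star-shaped about $(1,\dots,1)$, and hence contractible.

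The vertices of the configuration give distinct $3$-faces of this subcomplex. Their sum is a cycle mod $2$, because every edge of the configuration has two endpoints. It is therefore the boundary of a sum of $4$-faces of the subcomplex. By Lemma \ref{lem:vand} of the Appendix, the cochain $\Delta(Z)\theta(N,P)$ vanishes on the boundary of each of these $4$-faces.
\end{proof}

\begin{proposition}\label{prop:halving}
Let $n=2j+3$, $j\ge0$, and let $B$ be a bilinear form on $\cP_j$. If
$$\Psi(B):=\sum_{\pm v\text{ of level }j}\Delta(Z)\,B(z_N,z_P)\,B(z_P,z_N)=0,$$
then $B(u,u)=0$ for all $u\in\cP_j$.
\end{proposition}

\begin{proof}
For $j=0$ the sum is the single term $\Delta([3])B(1,1)^2$, so let $j\ge1$. The polarization of $\Psi$ is the sum of $\Delta(Z)B(z_N,z_P)B'(z_P,z_N)$ over all vertices of level $j$. It vanishes by Lemma \ref{lem:fill}, applied with $\theta=0$ when $|N|\ne j$. So by \eqref{eq:additive},
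$$\Psi(B)=\sum_{\alpha,\gamma}B_{\alpha\gamma}^2\,\beta_{\alpha\gamma},$$
where $(B_{\alpha\gamma})$ is the matrix of $B$ in the basis $\xi_0^{j-\alpha}\xi_1^\alpha$, and the $\beta_{\alpha\gamma}\in K$ do not depend on $B$.

To find the $\beta_{\alpha\gamma}$, take $B(u,u')=u(1,s)u'(1,s')$, where $s\ne s'$ are elements of $K$ different from the $t_p$. Put $\sigma_a=1/(s+t_a)$ and $\sigma'_a=1/(s'+t_a)$. For every triple $Z$ we have
$$(s+s')\,\Delta(Z)\prod_{a\in Z}\sigma_a\sigma'_a=\det(1,\sigma_a,\sigma_a')_{a\in Z}=\sum_{a<b\text{ in }Z}(\sigma_a\sigma'_b+\sigma_b\sigma'_a).$$

Each pair $\{a,b\}$ is contained in an odd number of the triples $Z$ that occur in $\Psi$. Indeed, along half of the great circle $v_a^\perp\cap v_b^\perp$ the level of the edges goes from some $i$ to $2j+1-i$ in steps of $\pm1$, and the vertices of level $j$ are the steps between $j$ and $j+1$.

Now use $\sum\sigma_a=\Pi'(s)/\Pi(s)$ and $\sigma_a\sigma_a'=(\sigma_a+\sigma_a')/(s+s')$. Writing $\Pi(s)=E(s^2)+sO(s^2)$, so that $\Pi'(s)=O(s^2)$, we obtain
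\begin{align*}
\Psi(B)&=\frac{\Pi(s)\Pi(s')}{s+s'}\sum_{a<b}(\sigma_a\sigma'_b+\sigma_b\sigma'_a)\\
&=\frac{(s+s')\Pi'(s)\Pi'(s')+\Pi'(s)\Pi(s')+\Pi(s)\Pi'(s')}{(s+s')^2}\\
&=\frac{E(s^2)O(s'^2)+E(s'^2)O(s^2)}{s^2+s'^2}.
\end{align*}
Since $K$ is infinite and $B_{\alpha\gamma}=s^\alpha s'^\gamma$, the $\beta_{\alpha\gamma}$ are the coefficients of the B\'ezoutian of $E$ and $O$. Lemma \ref{lem:bez} finishes the proof.
\end{proof}

The parameters $c_p$ allow us to pass from a configuration to all of its subconfigurations. For a linear functional $\Lambda$ on $R_D$ and a subset $T\subset[n]$, define
$$\Phi_T(\Lambda)=\sum_{\pm v,\ Z\cap T=\emptyset}\Delta(Z)\,\Lambda(y_T\,x_{N-T}\,y_{P-T})\,\Lambda(y_T\,x_{P-T}\,y_{N-T}).$$
This is a sum over the vertices of the configuration $V-T$.

\begin{proposition}\label{prop:derive}
If $\Phi_\emptyset(\Lambda)=0$, then $\Phi_T(\Lambda)=0$ for every $T$.
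\end{proposition}

\begin{proof}
The polarization of $\Phi_\emptyset$ is $\sum_v\Delta(Z)\theta(N,P)$, with $\theta(N,P)=\Lambda(x_Ny_P)\Lambda'(x_Py_N)$. We have
\begin{multline*}
\theta(N\cup a,P)+\theta(N,P\cup a)\\
=\Lambda(x_ax_Ny_P)\Lambda'(y_ax_Py_N)+\Lambda(y_ax_Ny_P)\Lambda'(x_ax_Py_N).
\end{multline*}
When we substitute $x_a=z_a+c_ay_a$, the two terms containing $c_a$ cancel, and what is left has degree at most two in $t_a$. By Lemma \ref{lem:fill}, $\Phi_\emptyset$ is additive.

Let $\partial_T=\prod_{p\in T}\partial/\partial c_p$, and let $\{\Lambda_i\}$ be the basis dual to the monomials of $R_D$. The parameter $c_p$ does not occur in the term of a vertex with $p\in Z$, and in every other term it occurs in exactly one linear factor $x_p$. Hence $\partial_T\Phi_\emptyset(\Lambda)=\Phi_T(\Lambda)$ whenever $\Lambda$ is an $\FF_2$-combination of the $\Lambda_i$. Applying this to $\Lambda_i+\Lambda_{i'}$, we see that the polarization of $\Phi_T$ is zero too. Since $\partial_T$ commutes with multiplication by squares, for an arbitrary $\Lambda=\sum b_i\Lambda_i$ we get
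\[\Phi_T(\Lambda)=\sum b_i^2\,\partial_T\Phi_\emptyset(\Lambda_i)=\partial_T\Phi_\emptyset(\Lambda). \qedhere\]
\end{proof}

\section{Flows on the middle edges}\label{sec:edges}

In this section the configuration has $n=2j+2$ vectors, $j\ge1$. A \emph{middle edge} is an edge with $|N|=|P|=j$. Its endpoints have level $j-1$ or $j$; we call vertices of these levels \emph{lower} and \emph{upper}. The antipodal map interchanges the two kinds.

At a lower vertex there are three middle edges $e_a$, $a\in Z$, with $N(e_a)=N\cup a$. At an upper vertex there are also three, and they all have the same set $N$ as the vertex.

\begin{definition}
A $K$-valued function $\alpha$ on the middle edges is \emph{admissible} if
\begin{enumerate}
\item $\sum_{a\in Z}\Delta(Z-a)\,\alpha(e_a)=0$ at every lower vertex;
\item $\alpha$ takes the same value on the three middle edges at every upper vertex.
\end{enumerate}
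It is \emph{one-sided} if, in addition, $\alpha(e)\alpha(-e)=0$ for all $e$.
\end{definition}

By Lemma \ref{lem:vand}, every linear functional $\varphi$ on $\cP_j$ defines an admissible function $\alpha_\varphi(e)=\varphi(z_{N(e)})$.

\begin{proposition}\label{prop:flow}
If $\alpha_\varphi$ is a linear combination of one-sided functions, then $\varphi=0$.
\end{proposition}

\begin{proof}
For admissible $\alpha$ and $\alpha'$, consider the $1$-chain
$$w(\alpha,\alpha')=\sum_e\Delta(Z(e))\,\alpha(e)\,\alpha'(-e)\,e$$
on $\Sph^3$. It is a cycle. At a lower vertex this follows from (1) for $\alpha$ and (2) for $\alpha'$, and at an upper vertex the roles are reversed.

The cycle $w(\alpha,\alpha)$ is invariant under the antipodal map. Taking one term from each antipodal pair of edges, we get a cycle on $\RR P^3$. Let
$$\kappa(\alpha)\in H_1(\RR P^3;K)=K$$
be its class. The polarization of the quadratic form $\kappa$ is the class of the projection of $w(\alpha,\alpha')$, which is zero because $H_1(\Sph^3;K)=0$. So $\kappa$ is additive. It clearly vanishes on one-sided functions. Under our hypothesis, therefore, $\kappa(\alpha_\varphi)=0$.

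We now compute $\kappa(\alpha_\varphi)$ for an arbitrary $\varphi$. Suppose first that $\varphi(u)=u(1,s)$, with $s\in K$ different from the $t_p$. A middle edge with $Z=\{a,b\}$ then has coefficient
$$\frac{(t_a+t_b)\Pi(s)}{(s+t_a)(s+t_b)}=\frac{\Pi(s)}{s+t_a}+\frac{\Pi(s)}{s+t_b}.$$
So our cycle on $\RR P^3$ is $\sum_p\Pi(s)(s+t_p)^{-1}\Gamma_p$, where $\Gamma_p$ is the cycle formed by the images of the middle edges that lie on the $2$-sphere $v_p^\perp\cap\Sph^3$.

On this $2$-sphere, the middle edges separate the $2$-faces of level at most $j$ from their antipodes, which have level at least $j+1$. A generic path from a point to its antipode therefore crosses them an odd number of times. Hence $\Gamma_p$ is nonzero in $H_1(\RR P^2;\FF_2)$, and so also in $H_1(\RR P^3;\FF_2)$. This gives
$$\kappa(\alpha_\varphi)=\Pi'(s)=\sum_{i=0}^j\varepsilon_{2j+1-2i}\,s^{2i},$$
where the $\varepsilon_i$ are the elementary symmetric functions of the $t_p$. Since $K$ is infinite, \eqref{eq:additive} now shows that for every $\varphi$,
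$$\kappa(\alpha_\varphi)=\sum_{i=0}^j\varphi(\xi_0^{j-i}\xi_1^i)^2\,\varepsilon_{2j+1-2i}.$$
By Lemma \ref{lem:squares}, this vanishes only if $\varphi=0$.
\end{proof}

\section{Passing through the levels}\label{sec:levels}

We return to $V$ and prove Theorem \ref{th:onto}. Let $\Lambda$ be a linear functional on $R_D$ that vanishes on $\pi(\cN(\ell,m))$. We must show that it vanishes on $R_{j,D-j}$ for all $j\le\ell$. For a binary form $g$ in $\eta_0,\eta_1$ we abbreviate $g(1,t_p)$ to $g(t_p)$. In particular $y_q(t_p)=t_p+t_q$.

\begin{lemma}\label{lem:rep}
For each $0\le j\le\ell$ there are linear functionals $\lambda_p$ on $M_j$, with $\lambda_p$ vanishing on $M_j\cap M^p$, such that
\begin{equation}\label{eq:rep}
\Lambda(\iota(w)\,g)=\sum_p g(t_p)\,\lambda_p(w)\qquad\text{for all }w\in M_j,\ g\in R_{0,D-j}.
\end{equation}
If $\Lambda$ vanishes on $R_D\cap I^{D-j+1}$, then each $\lambda_p$ vanishes on $M_j\cap IM$.
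\end{lemma}

\begin{proof}
For $j=\ell$, the existence of the $\lambda_p$ says that $\Lambda\circ\pi$ factors through the map \eqref{eq:eval}, which is our assumption.

Suppose that the $\lambda_p$ are given for some $j\ge1$. Let $w\in M_{j-1}$ and $g\in R_{0,D-j-1}$. We can compute $\Lambda(\iota(w)\eta_0\eta_1g)$ from \eqref{eq:rep} in two ways, attaching either $\eta_0$ or $\eta_1$ to $w$. Comparing the results gives
$$\sum_pg(t_p)\,\lambda_p(y_pw)=0 .$$
Lemma \ref{lem:indep}, with $i=j-1$ and $\delta=D-j-1$, yields $\lambda_p(y_pw)=0$, that is, $\lambda_p(\eta_1w)=t_p\lambda_p(\eta_0w)$. It follows that the functionals $w\mapsto\lambda_p(\eta_0w)$ satisfy \eqref{eq:rep} for $j-1$.

For the last assertion, apply \eqref{eq:rep} to $\eta_0w$ and $\eta_1w$ with $w\in M_{j-1}$. The left-hand side is zero, and we use Lemma \ref{lem:indep} again.
\end{proof}

\begin{lemma}\label{lem:vanish}
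We have $\Lambda(x_Ny_P)=0$ at every vertex of level at most $\ell$. Consequently $\Phi_T(\Lambda)=0$ for all $T$.
\end{lemma}

\begin{proof}
Take $w=[N]$ and $g=y_P$ in \eqref{eq:rep}. If $p\in P$, then $g(t_p)=0$. If $p\notin P$, then $\lambda_p(w)=0$ by \eqref{eq:support}. This proves the first assertion.

The levels of two antipodal vertices add up to $D\le2\ell+1$, so one of them is at most $\ell$. Thus every term of $\Phi_\emptyset(\Lambda)$ is zero, and Proposition \ref{prop:derive} applies.
\end{proof}

We now argue by induction on $j$. Let $0\le j\le\ell$, and assume that $\Lambda$ vanishes on $R_{i,D-i}$ for all $i<j$. Equivalently,
\begin{equation}\label{eq:ind}
\Lambda(R_D\cap I^{D-j+1})=0 .
\end{equation}
Let the $\lambda_p$ be as in Lemma \ref{lem:rep}; they vanish on $M_j\cap IM$. Define a bilinear form on $\cP_j\times\cP_{D-j}$ by
$$B(u,u')=\Lambda\bigl(u(\xi)\,u'(\eta)\bigr).$$
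We must prove that $B=0$. Since $x_p\equiv z_p \pmod I$, \eqref{eq:ind} allows us to replace $x$ by $z$ whenever $\Lambda$ is applied to a product with $D-j$ factors $y_p$. We will also use the fact that, for $r<n$, the products $z_T$ with $|T|=r$ span $\cP_r$, by Lagrange interpolation. There are three cases.

\subsection*{Below the middle: $2j<D$}
Let $|T|=D-2j$, so that $V-T$ has $2j+3$ vectors. A term of $\Phi_T(\Lambda)$ vanishes by \eqref{eq:ind} if $|N-T|<j$ or $|P-T|<j$. The remaining terms form the sum $\Psi$ of Proposition \ref{prop:halving}, for the configuration $V-T$ and the bilinear form $(u,u')\mapsto B(u,z_Tu')$.

By Lemma \ref{lem:vanish} this sum is zero, so $B(u,z_Tu)=0$. Hence $B(u,gu)=0$ for all $u\in\cP_j$ and $g\in\cP_{D-2j}$. By Lemma \ref{lem:bilinear}(1), $B=0$.

\subsection*{At the middle: $2j=D$}
The preceding argument, with $T=\emptyset$, shows that $B(u,u)=0$ for all $u$. In particular $B$ is symmetric. By Lemma \ref{lem:vanish}, $B(z_N,z_P)=0$ at every vertex of level $j$.

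Fix $p\ne q$. We will apply Proposition \ref{prop:halving} to $V-\{p,q\}$ and to the form
$$B'(u,u')=B(z_pu,z_qu')$$
on $\cP_{j-1}$. Let $v$ be a vertex of $V-\{p,q\}$ of level $j-1$, with negative set $N$ and positive set $P'$ in that configuration. Its term in $\Psi(B')$ is
$$\Delta(Z)\,B(z_pz_N,z_qz_{P'})\,B(z_qz_N,z_pz_{P'}).$$
If $\langle v_p,v\rangle$ and $\langle v_q,v\rangle$ have opposite signs, then $v$ has level $j$ in $V$, and one of the two factors is zero. Otherwise we may replace $v$ by $-v$ if necessary, and assume that both are positive. Then $v$ is a vertex of $V$ of level $j-1$, with $P=P'\cup\{p,q\}$.

Apply \eqref{eq:rep} with $w=x_p[N]$ and $g=y_qy_{P'}$. The summands with index outside $P$ vanish by \eqref{eq:support}, and those with index in $P-p$ vanish because of $g$. Thus
$$B(z_pz_N,z_qz_{P'})=\lambda_p(x_p[N])\,(t_p+t_q)\prod_{b\in P'}(t_b+t_p),$$
and there is a similar formula for the other factor.

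To recognize the resulting sum, let $\omega_b=W_0+t_bW_1+t_b^2W_2$, with new variables $W_i$. Choose a linear functional $L$ on the forms of degree $j+1$ in these variables such that
$$L(\omega_p\omega_qG)=G(t_pt_q,\,t_p+t_q,\,1)$$
for all $G$ of degree $j-1$. Then $L(\omega_P)=\prod_{b\in P'}(t_b+t_p)(t_b+t_q)$ for the set $P$ above. Put
$$\theta(N,P)=\lambda_p(x_p[N])\,\lambda_q(x_q[N])\,L(\omega_P)\quad\text{if }|N|=j-1,$$
and $\theta(N,P)=0$ otherwise. By \eqref{eq:support}, $\theta$ vanishes at a vertex of $V$ unless $p,q\in P$. Therefore
$$\Psi(B')=(t_p+t_q)^2\sum_v\Delta(Z)\,\theta(N,P),$$
where the sum is over all the vertices of $V$.

The function $\theta$ satisfies the hypothesis of Lemma \ref{lem:fill}. If $|N|=j-1$, then $\theta(N,P\cup a)$ has degree at most two in $t_a$. If $|N|=j-2$ and $C_N\ne\emptyset$, then
$$\lambda_p(x_p[N\cup a])=\lambda_p(z_ax_p[N]),$$
because $\lambda_p$ vanishes on $M_j\cap IM$. This has degree at most one in $t_a$, and the same is true with $q$ in place of $p$.

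It follows that $\Psi(B')=0$, and so $B(z_pu,z_qu)=0$ for all $u\in\cP_{j-1}$. This holds for $p=q$ as well. By Lemma \ref{lem:bilinear}(2), $B=0$.

\subsection*{Above the middle: $2j>D$}
Let $|T|=2j-D-1$ and $j'=D-j+1$. Then $V-T$ has $2j'+2$ vectors, and $|T|+j'=j$. If $e$ is a middle edge of $V-T$, then $e\subset C_{N(e)\cup T}$, so we may define
$$\alpha_p(e)=\lambda_p([N(e)\cup T]),\qquad p\in[n].$$

We claim that each $\alpha_p$ is one-sided. Condition (2) of admissibility is clear. At a lower vertex the class $[N\cup T]$ is defined, and the sum in condition (1) is
$$\lambda_p\Bigl([N\cup T]\sum_{a\in Z}\Delta(Z-a)\,x_a\Bigr).$$
The inner sum lies in $I$ by Lemma \ref{lem:vand}, so this is zero. Finally, one of the edges $e$ and $-e$ meets $H_p$, and $\alpha_p$ vanishes on that edge by \eqref{eq:support}.

Now let $g\in\cP_{D-j}$, and define $\varphi(u)=B(z_Tu,g)$ for $u\in\cP_{j'}$. By \eqref{eq:rep},
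$$\alpha_\varphi=\sum_pg(t_p)\,\alpha_p .$$
Proposition \ref{prop:flow} gives $\varphi=0$. Since $T$ and $g$ were arbitrary, $B=0$.

\smallskip

This completes the induction and the proof of Theorem \ref{th:onto}. Theorem \ref{th:lower} and the theorem of the introduction follow.

\appendix
\setcounter{section}{1}
\setcounter{theorem}{0}
\section*{Appendix}

\begin{lemma}\label{lem:vand}
If $h$ is a polynomial of degree at most $|Z|-2$, then
$$\sum_{a\in Z}\Delta(Z-a)\,h(t_a)=0 .$$
\end{lemma}

\begin{proof}
The sum is the expansion, along the last column, of the determinant with rows $(1,t_a,\dots,t_a^{|Z|-2},h(t_a))$. The last column is a combination of the others.
\end{proof}

\begin{lemma}\label{lem:squares}
Let $\varepsilon_1,\dots,\varepsilon_r$ be the elementary symmetric functions of $r$ of the variables $t_p$. The squarefree monomials in $\varepsilon_1,\dots,\varepsilon_r$ are linearly independent over the subfield $K^2$ of squares.
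\end{lemma}

\begin{proof}
The Jacobian of the $\varepsilon_i$ is a Vandermonde determinant. So there are derivations $\partial_i$ of $K$ with $\partial_i\varepsilon_{i'}=\delta_{ii'}$, and they annihilate $K^2$. Given a nontrivial relation, choose a monomial in it that is maximal for divisibility, and apply the derivations $\partial_i$ corresponding to its factors. Only its coefficient survives, which is a contradiction.
\end{proof}

\begin{lemma}\label{lem:bez}
Let $E(s^2)+sO(s^2)$ be the product of $2j+3$ distinct factors $s+t_p$, and write
$$\frac{E(s)O(s')+E(s')O(s)}{s+s'}=\sum_{\alpha,\gamma=0}^j\beta_{\alpha\gamma}s^\alpha s'^\gamma .$$
If $b_{\alpha\gamma}\in K$ and $\sum b_{\alpha\gamma}^2\beta_{\alpha\gamma}=0$, then $b_{\alpha\alpha}=0$ and $b_{\alpha\gamma}=b_{\gamma\alpha}$.
\end{lemma}

\begin{proof}
The coefficients $E_0,\dots,E_{j+1},O_0,\dots,O_j$ are the elementary symmetric functions of the $t_p$, and $O_{j+1}=1$. By Lemma \ref{lem:squares}, the elements
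$$[i,i']=E_iO_{i'}+E_{i'}O_i,\qquad 0\le i<i'\le j+1,$$
are linearly independent over $K^2$. The quotient in the statement equals
$$\sum_{i<i'}\ [i,i']\sum_{\substack{\alpha+\gamma=i+i'-1\\ \alpha,\gamma\ge i}}s^\alpha s'^\gamma .$$
So, for each $i<i'$, the sum of the $b_{\alpha\gamma}$ over the inner range is zero. For $i'=i+1$ this says that $b_{ii}=0$. For $\alpha<\gamma$, take the sum for $(i,i')=(\alpha,\gamma+1)$ and, if $\alpha+1<\gamma$, subtract the sum for $(\alpha+1,\gamma)$. What is left is $b_{\alpha\gamma}+b_{\gamma\alpha}=0$.
\end{proof}

\begin{lemma}\label{lem:bilinear}
\begin{enumerate}
\item Let $r\ge1$, and let $B$ be a bilinear form on $\cP_j\times\cP_{j+r}$. If $B(u,gu)=0$ for all $u\in\cP_j$ and $g\in\cP_r$, then $B=0$.
\item Let $j\ge1$, and let $B$ be an alternating form on $\cP_j$. If $B(hu,h'u)=0$ for all $u\in\cP_{j-1}$ and $h,h'\in\cP_1$, then $B=0$.
\end{enumerate}
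\end{lemma}

\begin{proof}
Index the monomials by the exponent of $\xi_1$.

(1) The hypothesis gives $B_{\alpha,\gamma}=0$ for $0\le\gamma-\alpha\le r$. Its polarization gives
$$B_{\alpha,\gamma}=B_{\gamma,\alpha}\ \text{ if }\gamma<\alpha,\qquad B_{\alpha,\gamma}=B_{\gamma-r,\alpha+r}\ \text{ if }\gamma>\alpha+r .$$
Since $r\ge1$, each of these substitutions brings $\gamma-\alpha$ strictly closer to the interval $[0,r]$. So every entry is zero.

(2) Taking $h=\xi_0$ and $h'=\xi_1$ gives $B_{\alpha,\alpha+1}=0$ and
$$B_{\alpha,\gamma+1}=B_{\gamma,\alpha+1}=B_{\alpha+1,\gamma}\qquad(0\le\alpha,\gamma<j).$$
Thus $B$ is constant on antidiagonals. Every antidiagonal contains an entry $B_{\alpha,\alpha}$ or $B_{\alpha,\alpha+1}$, and these are zero.
\end{proof}

\begin{thebibliography}{HNS}

\bibitem[AG]{AG} N. Alon and E. Gy\H{o}ri, \emph{The number of small semispaces of a finite set of points in the plane}, J. Combin. Theory Ser. A \textbf{41} (1986), 154--157.

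\bibitem[AH]{AH} K. Adiprasito and J. Hakavuori, \emph{Of links and rings}, arXiv:2612.37506.

\bibitem[Ba]{Ba} M. Balko, \emph{Proof of the Harary--Hill conjecture: an exposition}, arXiv:2610.34444.

\bibitem[BS]{BS} D. Bayer and B. Sturmfels, \emph{Cellular resolutions of monomial modules}, J. Reine Angew. Math. \textbf{502} (1998), 123--140.

\bibitem[CS]{CS} K. L. Clarkson and P. W. Shor, \emph{Applications of random sampling in computational geometry, II}, Discrete Comput. Geom. \textbf{4} (1989), 387--421.

\bibitem[Ec]{Ec} J. Eckhoff, \emph{Helly, Radon, and Carath\'eodory type theorems}, in: Handbook of Convex Geometry, North-Holland, 1993, 389--448.

\bibitem[HNS]{HNS} A. Hubard, C. S. Ndiaye and O. Sol\'e-Pi, \emph{Crossing numbers of simplicial complexes}, arXiv:2610.21017.

\bibitem[Li]{Li} J. Linhart, \emph{The Upper Bound Conjecture for arrangements of halfspaces}, Beitr\"age Algebra Geom. \textbf{35} (1994), 29--35.

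\bibitem[Mc]{Mc} P. McMullen, \emph{The maximum numbers of faces of a convex polytope}, Mathematika \textbf{17} (1970), 179--184.

\bibitem[NPS]{NPS} I. Novik, A. Postnikov and B. Sturmfels, \emph{Syzygies of oriented matroids}, Duke Math. J. \textbf{111} (2002), 287--317.

\bibitem[OA]{OA} OpenAI, \emph{The crossing number of complete graphs}, preprint, 2026, \texttt{github.com/openai/math}.

\bibitem[Pe]{Pe} G. W. Peck, \emph{On `$k$-sets' in the plane}, Discrete Math. \textbf{56} (1985), 73--74.

\bibitem[PP]{PP} S. A. Papadakis and V. Petrotou, \emph{The characteristic 2 anisotropicity of simplicial spheres}, arXiv:2012.09815.

\bibitem[PS]{PS} C. Peskine and L. Szpiro, \emph{Dimension projective finie et cohomologie locale}, Publ. Math. IH\'ES \textbf{42} (1973), 47--119.

\bibitem[SW]{SW} E. Streltsova and U. Wagner, \emph{Sublevels in arrangements and the spherical arc crossing number of complete graphs}, arXiv:2504.07770.

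\bibitem[SW2]{SW2} E. Streltsova and U. Wagner, \emph{Linear relations between face numbers of levels in arrangements}, arXiv:2504.07752.

\bibitem[Wa]{Wa} U. Wagner, \emph{On a geometric generalization of the Upper Bound Theorem}, Proc. 47th IEEE Symposium on Foundations of Computer Science, 2006, 635--645.

\bibitem[We]{We} E. Welzl, \emph{Entering and leaving $j$-facets}, Discrete Comput. Geom. \textbf{25} (2001), 351--364.

\end{thebibliography}

\end{document}
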